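\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathfrak e}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Vector-valued maximal inequalities without regularity]{Maximal ergodic inequalities on vector-valued $L_p$-spaces for semigroups that are not regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p,q<\infty$ with $q\neq2$, and let $\{T_t\}_{t>0}$ be a strongly continuous semigroup on $L_p(X)$ which is contractive on $L_p(X;\ell_q)$. With no positivity or regularity assumption, we prove that
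$$\Big\|\Big(\sum_k\sup_{t>0}\Big|\frac1t\int_0^tT_sf_k\,ds\Big|^q\Big)^{1/q}\Big\|_p\les\Big\|\Big(\sum_k|f_k|^q\Big)^{1/q}\Big\|_p.$$
For $q=2$ this is false, whatever $p$ is. The inequality holds for all contraction semigroups on $L_p$ exactly when $p\le q<2$ or $2<q\le p$.

We deduce that for every UMD lattice the regularity assumption in Xu's maximal theorem can be replaced by a strictly weaker one. We also determine which lattices, among the subspaces ($p<2$) and quotients ($p>2$) of $L_p$, admit the maximal inequality for all contraction semigroups.
\end{abstract}
\maketitle

\section{Introduction}

Let $1<p<\infty$ and let $\{T_t\}_{t>0}$ be a strongly continuous contraction semigroup on $L_p(X,\mu)$. Scalars are complex and measures are $\sigma$-finite. Given a Banach lattice $E$ of measurable functions on $(\Omega,\nu)$, put
$$A_t=\frac1t\int_0^tT_s\,ds,\qquad \M(f)(x,\omega)=\sup_{t>0}|A_t(f(\cdot,\omega))(x)|.$$
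We study the inequality
\begin{equation}\label{max}
\|\M(f)\|_{L_p(X;E)}\les\|f\|_{L_p(X;E)},
\end{equation}
which is understood first for $f\in L_p(X)\otimes E$ and then by density. Constants in $\les$ and $\approx$ may depend on the exponents and on $E$, but not on the functions or the semigroup.

The scalar inequality for positive contractions goes back to Akcoglu \cite{Ak}. Charpentier and Deleaval \cite{ChD} obtained \eqref{max} for Dunford--Schwartz semigroups and $E=\ell_q$, $1<q<p$. Xu \cite[Theorem 1]{Xu} proved it for every UMD lattice $E$ when the $T_t$ are \emph{regular}. This means that they are contractive on $L_p(X;\ell_\infty)$, or equivalently on $L_p(X;Y)$ for every Banach space $Y$. His proof uses a dilation, and regularity is essential to it. The recent dilation-free proof of Akcoglu's theorem in \cite{GHR} depends on positivity as well. For general contractions of $L_2$ even the scalar inequality fails \cite{Bu1}. Carbonaro and Dragi\v cevi\'c \cite{CD2} obtained scalar maximal inequalities for elliptic operators with complex coefficients, by comparison with positive semigroups.

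Call an operator on $L_p(X)$ \emph{$\ell_q$-contractive} if its tensor extension is a contraction of $L_p(X;\ell_q)$. Our main result is that for $E=L_q$ with $q\ne2$, contractivity on the space $L_p(X;E)$ itself is enough.

\begin{thm}\label{main}
Let $1<p,q<\infty$ and $q\ne2$. If $\{T_t\}_{t>0}$ is a strongly continuous semigroup of $\ell_q$-contractive operators on $L_p(X)$, then \eqref{max} holds for $E=L_q(\Omega)$, with a constant depending only on $p$ and $q$. The same is true for the averages $a_n(T)=\frac1n\sum_{k=0}^{n-1}T^k$ of an $\ell_q$-contractive operator $T$.
\end{thm}

For $q=p$ this is a scalar statement about contractions of $L_p$. Our concern is the vector-valued case $q\ne p$. The range $p<q<2$ can be reached from the scalar case through $q$-stable variables, but we know of no such reduction for the other values of $q$. Theorem~\ref{sharp} below shows that there is none for $q=2$.

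Theorem~\ref{main} leads to an extension of Xu's theorem for every UMD lattice. Let $0<\theta<1$. Consider a measurable family of uniformly equivalent norms on $\C^n$, indexed by the boundary of the strip $0<\re\zeta<1$ and Hilbertian on the line $\re\zeta=1$. Following \cite{Pi}, we call its complex interpolation space at $\zeta=\theta$, in the sense of \cite{CC}, a $\theta$-Euclidean space. We say that an operator on $L_p(X)$ is \emph{$\theta$-regular} if it is contractive on $L_p(X;Y)$ for all these spaces $Y$.

\begin{thm}\label{umd}
Let $1<p<\infty$ and $E=(E_0,L_2(\Omega))_\eta$, where $E_0$ is a UMD lattice and $0<\eta<1$. If $0<\theta<\min(\eta,2/p,2/p')$, then \eqref{max} holds for every strongly continuous semigroup of $\theta$-regular operators on $L_p(X)$.
\end{thm}

Every UMD lattice has this form \cite{RdF}, and regular operators are $\theta$-regular for all $\theta$. The new class is strictly larger. For instance, for $0<\varphi<\theta\pi/2$ the semigroup $\exp(te^{i\varphi}\Delta)$ on $L_p(\mathbb R)$ is $\theta$-regular by Stein interpolation, while its kernels have $L_1$-norm greater than one.

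Finally we consider contraction semigroups with no further assumption.

\begin{thm}\label{sharp}
Let $1<p<\infty$. Say that $E$ is $p$-admissible if \eqref{max} holds for every strongly continuous contraction semigroup on every $L_p$-space.
\begin{enumerate}[\rm(i)]
\item For $1<q<\infty$, the lattice $\ell_q$ is $p$-admissible if and only if $p\le q<2$ or $2<q\le p$.
\item Let $p\neq2$. Suppose that $E$ is isomorphic to a subspace of an $L_p$-space if $p<2$, and to a quotient of one if $p>2$. Then $E$ is $p$-admissible if and only if it does not contain the spaces $\ell_2^n$ uniformly on disjointly supported vectors.
\end{enumerate}
\end{thm}

Every contraction of $L_p$ is $\ell_2$-contractive. Hence, by (i), the condition $q\ne2$ in Theorem~\ref{main} is necessary for each $p$.

The proof of Theorem~\ref{main} attaches an energy to the semigroup and shows that, for $q\ne2$, a smoothed pointwise maximum increases this energy by at most a constant factor. A running maximum can then be built along lacunary times, the lacunarity absorbing that factor. Several ideas are borrowed. Going back and forth through the duality map is Ando's device for contractive projections \cite{An}. The Fourier argument in Lemma~\ref{mult} is akin to that in Rudin's equimeasurability theorem \cite{Ru}. The functionals $\Phi_F$ are mixed-norm versions of the shifted $N$-functions of \cite{DE}. Section~\ref{s3} is modelled on Burkholder's method for martingales \cite{Bu2} and on its heat-flow form \cite{CD1}.

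Section~\ref{s2} develops the energy estimates. Theorem~\ref{main} is proved in Section~\ref{s3}, and the other two theorems in Section~\ref{s4}. The last section contains two consequences and the questions that we leave open.

\section{Energy and multipliers}\label{s2}

In this section and in Lemmas~\ref{osc} and \ref{lac}, we assume that $1<p,q<\infty$ and $T_t=e^{-tL}$, where $L$ is bounded on $L_p(X;\ell_q)$ and $\|T_t\|\le e^{-ct}$ on that space for some $c>0$. No estimate will depend on $\|L\|$ or $c$. Hilbert spaces embed isometrically into $L_q$, so the same bounds hold on $L_p(X;L_q(\Omega;H))$ for every $\Omega$ and every finite-dimensional Hilbert space $H$. No estimate will depend on $\Omega$ or $H$ either.

For $F$ in such a space, $\|F\|$ is its norm, $|F|$ is the function $\|F(x,\omega)\|_H$ on $X\times\Omega$, and $|F|_q$ is the function $\|F(x,\cdot)\|_{L_q(\Omega;H)}$ on $X$. We join functions in two ways. The function $F\oplus G$ lives on the disjoint union of the two $\omega$-spaces. When these spaces coincide, $(F,G)$ lives on $X\times\Omega$ and takes values in the orthogonal sum of the Hilbert spaces. Thus
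$$|F\oplus G|_q^q=|F|_q^q+|G|_q^q,\qquad |(F,G)|^2=|F|^2+|G|^2.$$
We use the real pairing $\la F,G\ra=\re\iint(F|G)_H\,d\nu\,d\mu$. Set
\begin{gather*}
N(F)=\tfrac1p\|F\|^p,\qquad JF=|F|_q^{p-q}|F|^{q-2}F,\\
\rho_F(v)=N(F+v)-N(F)-\la v,JF\ra,\\
\Phi_F(v)=\int_X(|F|_q+|v|_q)^{p-q}\int_\Omega(|F|+|v|)^{q-2}|v|^2\,d\nu\,d\mu.
\end{gather*}
In the last formula $v$ may take values in another Hilbert space than $F$. A star indicates the corresponding object for $p'$, $q'$ and $T_t^*$, and all results of this section apply to these objects too. The map $J$ is the gradient of $N$, and $J^{-1}$ is the gradient of $N^*$. The functions $\rho_F$ and $\rho^*_{JF}$ are Legendre conjugates.

\begin{lem}\label{breg}
We have $\rho_F(v)\approx\Phi_F(v)$.
\end{lem}

\begin{proof}
It suffices to treat the case where $X$ is a point. Suppose first that $|v|_q\le|F|_q/2$. Put $F_t=F+tv$, $k=\re(F_t|v)_H$ and
$$a=\int|F_t|^{q-2}|v|^2,\quad b=\int|F_t|^{q-4}k^2,\quad c=|F_t|_q^{-q}\Big(\int|F_t|^{q-2}k\Big)^2.$$
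Then $0\le c\le b\le a$. The derivative of $t\mapsto N(F_t)$ is absolutely continuous, and
$$\frac{d^2}{dt^2}N(F_t)=|F_t|_q^{p-q}\big[(a-b)+(q-1)(b-c)+(p-1)c\big]\approx|F|_q^{p-q}a.$$
We conclude by Taylor's formula and the elementary estimate $\int_0^1(1-t)|F_t|^{q-2}dt\approx(|F|+|v|)^{q-2}$.

If $|v|_q\gtrsim|F|_q$, then $\Phi_F(v)\approx|v|_q^p$ by H\"older's inequality, and $\rho_F(v)\les|v|_q^p$. The bound $\rho_F(v)\gtrsim|v|_q^p$ is clear when $|v|_q\ge K|F|_q$ for a large constant $K$. Otherwise it follows from $\rho_F(v)\ge\rho_F(v/2K)$ and the first case.
\end{proof}

We shall use the following properties of $\Phi$.
\begin{enumerate}[(P1)]
\item $\Phi_F(v)$ depends only on $|F|$ and $|v|$, and changes by a bounded factor if $|F|$ is replaced by a comparable function. For $\lambda\ge1$ we have $\Phi_F(\lambda v)\le\lambda^d\Phi_F(v)$, where $d=|p-q|+|q-2|+2$. Up to constants, $\Phi_F$ is convex, hence subadditive and increasing in $|v|$.
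\item $|\la v,w\ra|\le\e\Phi_F(v)+C_\e\Phi^*_{JF}(w)$ for every $\e>0$. The same holds with $\e$ and $C_\e$ interchanged.
\item $\Phi_{F\oplus G}(v\oplus0)\le\Phi_F(v)$ if $p\le q$. For all $p,q$, the two sides are comparable if $|G|_q\les|F|_q$.
\item $\Phi_{(F,G)}(v)\les\Phi_{F\oplus G}(v\oplus0)$ if $q\le2$. The reverse inequality holds if $q\ge2$.
\end{enumerate}
Convexity comes from Lemma~\ref{breg}. For (P2), apply Young's inequality for $\rho_F$ and $\rho^*_{JF}$ to $\e\la v,w/\e\ra$ or to $\e\la v/\e,w\ra$. The rest is read off from the definition.

Fix $0<\alpha<1$ and define
$$B=L^\alpha=c_\alpha\int_0^\infty(I-T_t)\frac{dt}{t^{1+\alpha}},\qquad P_s=e^{-sB},$$
$$\E(F)=\la BF,JF\ra,\qquad [v]_F=\int_0^\infty\Phi_F(v-T_tv)\frac{dt}{t^{1+\alpha}}.$$
These quantities are finite because $L$ is bounded. We call $\E(F)$ the \emph{energy} of $F$. Note that $\E^*(JF)=\E(F)$.

\begin{lem}\label{energy}
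We have $\E(F)\approx[F]_F\approx[JF]^*_{JF}$. Moreover,
\begin{gather}
|\la Bv,w\ra|\le\e[v]_F+C_\e[w]^*_{JF},\label{young}\\
N(F)=\int_0^\infty\E(P_sF)\,ds.\label{total}
\end{gather}
\end{lem}

\begin{proof}
Put $e_t=\la F-T_tF,JF\ra$. Contractivity gives
\begin{equation}\label{defect}
\rho_F(T_tF-F)\le e_t,\qquad\rho^*_{JF}(T_t^*JF-JF)\le e_t.
\end{equation}
Hence $[F]_F+[JF]^*_{JF}\les\E(F)$. From $(I-T_t)^2=2(I-T_t)-(I-T_{2t})$ we get
$$(2-2^\alpha)\la Bv,w\ra=c_\alpha\int_0^\infty\la v-T_tv,w-T_t^*w\ra\frac{dt}{t^{1+\alpha}}.$$
So (P2) yields \eqref{young}, also with $\e$ and $C_\e$ interchanged. Taking $v=F$, $w=JF$ and $\e$ small gives the two remaining inequalities in the first assertion. Finally, $\frac d{ds}N(P_sF)=-\E(P_sF)$, and $P_sF\to0$ by the exponential decay of $T_t$.
\end{proof}

For the next two lemmas fix a number $\ee\ge0$. We call $Z$ \emph{controlled} if $\E(Z)\les\ee$. Thus $Z$ is controlled if and only if $JZ$ is, for the starred energy. A \emph{multiplier} of a controlled $Z$ is a real function $\xi$ of $(x,\omega)$ with
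$$|\xi|\les1\quad\text{and}\quad[\xi Z]_Z\les\ee.$$
Its values on $\{Z=0\}$ are irrelevant. The statements below are quantitative: the constants in a conclusion depend only on $p,q,\alpha$, the smooth functions involved, and the constants in the hypotheses.

Constants and linear combinations of multipliers are multipliers. A function $\xi\approx1$ is a multiplier if and only if $\xi Z$ is controlled. If $Z=y\oplus u$, the indicator functions of the two components are multipliers.

\begin{lem}\label{mult}
Let $q\ne2$ and let $Z$ be controlled.
\begin{enumerate}[\rm(i)]
\item $Z$ and $JZ$ have the same multipliers. If $\xi$ is one of them and $\chi$ is real and smooth on a compact interval containing its range, then $\chi(\xi)$ is one too. In particular, products of multipliers are multipliers.
\item Let $p\ne q$. If $G$ is controlled and $|G|_q\approx|Z|_q$, then $|G|_q/|Z|_q$ is a multiplier of $Z$. If $\xi$ is a multiplier of $Z$, so is its mean $|Z|_q^{-q}\int_\Omega\xi|Z|^q\,d\nu$.
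\end{enumerate}
\end{lem}

\begin{proof}
(i) By symmetry we may assume $q<2$. Let $\xi$ be a multiplier of $Z$. Put $\vartheta=\arctan\xi$ and $Z_1=\sqrt{1+\xi^2}\,Z$. Normalize the Haar measure on the circle $\mathbb T$ so that $\int|\cos w|^qdw=1$, and define on $X\times(\Omega\times\mathbb T)$
$$F=(\cos w+\xi\sin w)Z=\cos(w-\vartheta)Z_1.$$
Then $|F|_q=|Z_1|_q$ and $JF=h(w-\vartheta)JZ_1$, where $h=|\cos|^{q-2}\cos$. Since $|\cos|^{q-2}$ is integrable, every bounded function $\kappa$ on $\mathbb T$ satisfies
\begin{equation}\label{circle}
\Phi_F(\kappa\otimes v)\les\Phi_F(1\otimes v)\les\Phi_{Z_1}(v)\approx\Phi_Z(v).
\end{equation}
Thus $[F]_F\les[Z]_Z+[\xi Z]_Z$, and $F$ is controlled. For $W$ on $X\times\Omega\times\mathbb T$ let $W_\kappa=\int W\kappa\,dw$. By (P2) and \eqref{circle},
$$\la v,W_\kappa\ra=\la\bar\kappa\otimes v,W\ra\le\rho_{Z_1}(v)+C\Phi^*_{JF}(W).$$
Taking the supremum in $v$ gives $\Phi^*_{JZ_1}(W_\kappa)\les\Phi^*_{JF}(W)$. With $W=JF-T_t^*JF$ we obtain
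$$[(h*\kappa)(\vartheta)JZ_1]^*_{JZ_1}\les\ee.$$

For odd $n$, the Fourier coefficient $\hat h(n)$ is a fixed multiple of
$$\int_{-\pi/2}^{\pi/2}\cos^{q-1}w\,\cos nw\,dw=\frac{2^{1-q}\pi\,\Gamma(q)}{\Gamma(\frac{q+1+n}2)\Gamma(\frac{q+1-n}2)}.$$
As $1<q<2$, this is nonzero, and its modulus is comparable to $|n|^{-q}$. Hence every smooth function on $\mathbb T$ which changes sign under translation by $\pi$ equals $h*\kappa$ for a smooth $\kappa$. Since $\vartheta$ stays in a compact subinterval of $(-\pi/2,\pi/2)$, it follows that $[\chi(\xi)JZ_1]^*_{JZ_1}\les\ee$ for every smooth complex $\chi$.

Take $\chi=e^{\pm i\psi}$ with $\psi$ real. Then $e^{\pm i\psi(\xi)}JZ_1=J(e^{\pm i\psi(\xi)}Z_1)$ has the same modulus as $JZ_1$, so it is controlled. Therefore $e^{\pm i\psi(\xi)}Z_1$ is controlled, and $[\cos\psi(\xi)\,Z_1]_Z\les\ee$. On a compact interval every smooth real function of $t$ is a constant multiple of some $\sqrt{1+t^2}\cos\psi(t)$. So the multipliers of $Z$ are stable under smooth functions, and under products by polarization.

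In particular $e^{\pm i\psi(\xi)}Z$ is controlled, hence so is $e^{\pm i\psi(\xi)}JZ$. Choosing $\cos\psi(t)$ proportional to $t$ shows that $\xi$ is a multiplier of $JZ$.

Conversely, let $\xi$ be a multiplier of $JZ$. After adding a constant, $\xi\approx1$. By (P3), $JZ\oplus\xi JZ$ is controlled. Its image under $J^{-1}$ is $\sigma Z\oplus\sigma\xi^{q'-1}Z$ for a function $\sigma\approx1$. Thus $\sigma$ and $\sigma\xi^{q'-1}$ are multipliers of $Z$, and so is $\xi$.

(ii) By (P3), $Z\oplus G$ is controlled. The first component of $J(Z\oplus G)$ is $\sigma JZ$, where $\sigma=(1+|G|_q^q/|Z|_q^q)^{(p-q)/q}$. So $\sigma$ is a multiplier, and (i) gives the first claim. For the second we may assume $\xi\approx1$ and take $G=\xi^{1/q}Z$.
\end{proof}

Fix a smooth probability density $\varrho$ supported in $[1/2,2]$ and with mean one. Set
$$\gamma(a,b)=\int\max(a,\tau b)\varrho(\tau)\,d\tau,\qquad a,b\ge0.$$
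This function is homogeneous, nondecreasing in each variable, and smooth away from the origin. It satisfies $\max(a,b)\le\gamma(a,b)\le2\max(a,b)$, with equality on the left if $a\ge2b$ or $b\ge2a$.

\begin{lem}\label{glue}
Let $q\ne2$. Let $y,u$ be defined on $X\times\Omega$, and suppose that $Z=y\oplus u$ is controlled.
\begin{enumerate}[\rm(i)]
\item Let $\chi$ be real, smooth on $(0,\infty)$, and constant near $0$ and near $\infty$. Then $\chi(|u|/|y|)$, placed on either component, is a multiplier of $Z$.
\item There is a controlled Hilbert space valued function $y'$ on $X\times\Omega$ with $|y'|=\gamma(|y|,|u|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $q<2$. Put $r=|u|/|y|$ and $F=(y,u)$. By (P4), $F$ is controlled. Write $JF=(G_1,G_2)$. We have $|JZ|_{q'}\approx|JF|_{q'}$, and $|JZ|\les|JF|$ on each component. Since $q'>2$,
$$[G_1\oplus G_2]^*_{JZ}\les[G_1]^*_{JF}+[G_2]^*_{JF}\les\ee.$$
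Now $G_1\oplus G_2=(|F|_q/|Z|_q)^{p-q}\,\xi JZ$, where
$$\xi=(1+r^2)^{(q-2)/2}\oplus(1+r^{-2})^{(q-2)/2}.$$
So $\xi$ is a multiplier, by Lemma~\ref{mult}. On each component $\chi(r)$ is a smooth function of $\xi\in[0,1]$. This proves (i).

Let $\psi$ be smooth, equal to $0$ on $[0,1/2]$ and to $\pi/2$ on $[2,\infty)$. Put $\chi_1=\gamma(1,r)\cos\psi(r)$, $\chi_2=r^{-1}\gamma(1,r)\sin\psi(r)$ and $y'=(\chi_1y,\chi_2u)$. Then $|y'|=\gamma(|y|,|u|)\approx|F|$. By (P4) and (i), $[y']_{y'}\les[\chi_1y\oplus\chi_2u]_Z\les\ee$.

If $q>2$, we apply the above to $JZ$. The moduli of its components have ratio $r^{q-1}$, so (i) follows. The construction of $y'$ works equally for the function $\gamma(a^{q'-1},b^{q'-1})^{q-1}$. It provides a controlled $G$ with $|JG|=|Z|_q^{p-q}\gamma(|y|,|u|)^{q-1}$. Then $|G|_q\approx|Z|_q$, and
$$y'=(|G|_q/|Z|_q)^{(p-q)/(q-1)}G$$
has the required modulus. It is controlled by Lemma~\ref{mult}, applied to $G$.
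\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s3}

In the next two lemmas $\Omega$ is finite and $f\in L_p(X;L_q(\Omega))$. The first one reduces the problem to lacunary times, and it holds for $q=2$ as well.

\begin{lem}\label{osc}
The function $\mathcal O(f)=\sup_{0<t\le t'\le2t}|A_tf-A_{t'}f|$ satisfies $\|\mathcal O(f)\|\les\|f\|$.
\end{lem}

\begin{proof}
Let $r=\min(p,q)$ and take $\alpha<1-1/r$. For an integer $n\ge0$ put $D_{n,h}=T_{nh}A_h(I-T_h)$. Let $K=\sum_h\pm D_{n,h}$, a finite sum over $h\in2^{\mathbb Z}$ with arbitrary signs.

\emph{Step 1.} We show that for every $F$
\begin{equation}\label{KF}
[KF]_F\les(n+2)^\alpha\E(F).
\end{equation}
With $e_t$ as in \eqref{defect}, (P2) gives
$$e_{s+t}=e_s+e_t-\la F-T_sF,JF-T_t^*JF\ra\les e_s+e_t.$$
Averaging, we find $e_t\les\frac1t\int_0^te_s\,ds\le\bar e(t)$, where $\bar e(t)=\int_0^te_s\,ds/s$. The function $\bar e$ is nondecreasing, and $\int_0^\infty\bar e(t)t^{-1-\alpha}dt\approx\E(F)$.

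Every contraction $S$ satisfies
$$\sum_\pm\rho_F(SF-F\pm Sv)\le\rho_F(v)+\rho_F(-v)+2\la F-SF,JF\ra.$$
Hence, if $S$ is an average of operators $T_\tau$ with $\tau\le t$,
\begin{equation}\label{move}
\Phi_F(Sv)\les\Phi_F(v)+\bar e(t).
\end{equation}
Use this with $v=F-T_hF$, together with the identity $(I-T_t)A_h=\frac thA_t(I-T_h)$. We get
$$\Phi_F(D_{n,h}F)\les\bar e((n+2)h),\qquad\Phi_F\Big(\frac ht(I-T_t)D_{n,h}F\Big)\les\bar e((n+2)h)\quad(t<h).$$
Split $K$ at $h=t$. For $h>t$ use convexity with the weights $t/h$. For $h\le t$, first remove $I-T_t$ from the whole sum by \eqref{move}, and then use convexity with the weights $(h/t)^{\alpha/(2d-2)}$. This gives
$$\Phi_F((I-T_t)KF)\les\bar e(t)+\sum_h\min\big(t/h,(t/h)^{\alpha/2}\big)\,\bar e((n+2)h).$$
Integrating in $t$, we obtain $[KF]_F\les\E(F)+\sum_hh^{-\alpha}\bar e((n+2)h)$, and \eqref{KF} follows.

\emph{Step 2.} We show that $\|K\|\les(n+2)^\alpha$. By duality we may assume $p\le q$. For a small $\delta>0$ put
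$$u_s=P_sf,\quad v_s=\delta(n+2)^{-\alpha}Ku_s,\quad F_s=(u_s,v_s),\quad Z_s=u_s\oplus v_s.$$
By \eqref{KF} and (P1), $[v_s]_{F_s}\les\delta\E(F_s)$. By (P3) and (P4), the quantity $\E(u_s)+[v_s]_{F_s}$ dominates $\E(F_s)$ if $q\le2$, and $\E(Z_s)$ if $q\ge2$. Integrate in $s$ and use \eqref{total} and $N(F_0)\approx N(Z_0)$. In both cases
$$N(F_0)\les N(f)+\delta N(F_0).$$
For $\delta$ small this gives $\|v_0\|\les\|f\|$.

\emph{Step 3.} Averaging over the signs shows that $f_n=\sup_{h\in2^{\mathbb Z}}|D_{n,h}f|$ satisfies $\|f_n\|\les(n+2)^\alpha\|f\|$. Consider the piecewise linear interpolants of $t\mapsto tA_tf$ on $[0,2^k]$. Those with meshes $h=2^{k-l}$ and $2h$ differ by at most $\frac h2\max_{n<2^l}|D_{n,h}f|$. Therefore
$$|A_tf-A_{2^k}f|\le\sum_{l\ge1}2^{-l}\max_{n<2^l}f_n,\qquad2^{k-1}\le t\le2^k.$$
Since $L_p(L_q)$ is $r$-convex, the right side has norm $\les\sum_l2^{l(\alpha+1/r-1)}\|f\|$.
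\end{proof}

From now on $\alpha=1/2$ and $u_s=P_sf$.

\begin{lem}\label{lac}
Let $q\ne2$. There is $\Lambda\ge2$, depending only on $p,q$, with the following property. Given $f$, $t_0>0$ and $n\ge1$, put $t_k=\Lambda^{-k}t_0$. Then there are $s_k\in[t_k,2t_k]$ such that
$$\big\|\max_{1\le k\le n}|u_{s_k}|\big\|\les\|f\|.$$
\end{lem}

\begin{proof}
Each functional differentiated below is the integral over $X$ of a $C^1$ function of $u_s(x)\in\C^\Omega$. Its gradient is dominated by the second component of the corresponding $JZ$, so we may differentiate under the integral. Lemmas~\ref{mult} and \ref{glue} are always applied with $\ee=\E(Z)$.

\emph{Case $p\le q$.} Choose $s_k$ with $t_k\E(u_{s_k})\le\int_{t_k}^{2t_k}\E(u_s)\,ds$. By (P3), $\E(y\oplus u)\les\E(y)+\E(u)$. Starting from $y_0=0$, Lemma~\ref{glue} therefore gives functions $y_k$ with
$$|y_k|=\gamma(|y_{k-1}|,|u_{s_k}|),\qquad\E(y_k)\le C_1\big(\E(y_{k-1})+\E(u_{s_k})\big).$$
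Take $\Lambda\ge2C_1$. Multiplying by $t_k$, summing and using \eqref{total}, we get $\sum_kt_k\E(y_k)\les N(f)$.

Put $\beta(y,u)=N(\Gamma)$, where $\Gamma=\gamma(|y|,4|u|)$. For fixed $y$ and $Z=y\oplus u_s$ we have
$$\frac d{ds}\beta(y,u_s)=-\la BZ,(0\oplus\xi)JZ\ra,$$
where
$$\xi=\Big(\frac{|\Gamma|_q}{|Z|_q}\Big)^{p-q}\cdot4\,\partial_2\gamma(|y|,4|u_s|)\Big(\frac\Gamma{|u_s|}\Big)^{q-1}.$$
By Lemma~\ref{glue}(ii), $\Gamma$ is the modulus of a controlled function, so the first factor is a multiplier. The remaining factor is a smooth function of $|u_s|/|y|$, equal to $0$ near $0$ and to $4^q$ near $\infty$. Hence $0\oplus\xi$ is a multiplier, and \eqref{young} gives
$$\Big|\frac d{ds}\beta(y,u_s)\Big|\les\E(Z)\les\E(y)+\E(u_s).$$

Next, $\gamma(\gamma(a,b),4b)=\gamma(a,4b)$. Indeed, $\gamma(a,b)=a$ if $a\ge2b$, and otherwise both sides equal $4b$. Thus $\beta(y_k,u_{s_k})=\beta(y_{k-1},u_{s_k})$. Telescoping yields
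$$N(y_n)\le\beta(y_n,u_{s_n})\les N(u_{s_1})+\sum_{k=1}^{n-1}\int_{s_{k+1}}^{s_k}\big(\E(y_k)+\E(u_s)\big)ds\les N(f).$$
As $|y_n|\ge\max_k|u_{s_k}|$, this settles the first case.

\emph{Case $p>q$.} Now the first part of (P3) is available only in the dual space, so we build the running maximum there. Given $G\in L_{p'}(X;L_{q'}(\Omega;H))$ and $u\in L_p(X;L_q(\Omega))$, put $a=|G|_{q'}^{q'}$ and $b=|u|_q^q$. Define $R=R(a,b)$ by $R(0,0)=0$ and otherwise by
\begin{equation}\label{R}
aR^{-(p-1)q'}+bR^{-q}=1.
\end{equation}
The function $R$ increases with $a$ and $b$, and $R\approx|G|_{q'}^{p'-1}+|u|_q$. Let
$$g=R^{p-q}|u|^{q-2}u,\qquad Z=Z(G,u)=J^{-1}(G\oplus g).$$
Then \eqref{R} says that $|G\oplus g|_{q'}=R^{p-1}$. Hence $|Z|_q=R$, and the second component of $Z$ is $u$.

Fix a smooth nondecreasing function $m$ on $[0,\infty)$ which is constant near $0$ and near $\infty$, with $m'>0$ on $[1/2,2]$. Adding a constant, we arrange that $m_1(r)=m(r)-rm'(r)\ge0$. Define
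$$\beta_1(G,u)=\frac1q\int_X\int_0^bR(a,b')^{p-q}\,db'\,d\mu,\qquad\beta_2(G,u)=\iint|u||g|\,m\Big(\frac{|G|}{|g|}\Big)d\nu\,d\mu.$$
Both are nonnegative and nondecreasing in $|G|$, and both are $\les\int R^{p-q}|u|_q^q\,d\mu$.

Keep $G$ fixed and let $u=u_s$. By \eqref{young}, and by (P3) for $p'<q'$,
$$-\frac d{ds}\beta_1=\la Bu,g\ra=\E(Z)-\la BZ,G\oplus0\ra\ge\tfrac12\E(Z)-C\E^*(G).$$
To differentiate $\beta_2$, put $r=|G|/|g|$, $\tau=bR^{-q}$ and $\sigma=R^{-q}\int_\Omega m_1(r)|u|^qd\nu$. From \eqref{R},
$$\frac{\dot R}R=\frac{qR^{-p}\int_\Omega\re(\dot u\bar g)\,d\nu}{(p-1)q'(1-\tau)+q\tau}.$$
The integrand of $\beta_2$ has derivative
$$\big(m(r)+(q-1)m_1(r)\big)\re(\dot u\bar g)+(p-q)\frac{\dot R}R\,m_1(r)|u||g|.$$
Thus $\frac d{ds}\beta_2=-\la BZ,(0\oplus\xi)JZ\ra$, where
$$\xi=m(r)+(q-1)m_1(r)+\frac{q(p-q)\sigma}{(p-1)q'(1-\tau)+q\tau}.$$
By Lemma~\ref{glue}(i) for $JZ$, the functions $0\oplus m(r)$ and $0\oplus m_1(r)$ are multipliers. So are $\tau$ and $\sigma$, which are the means of $0\oplus1$ and $0\oplus m_1(r)$. Hence $0\oplus\xi$ is a multiplier, and $|\frac d{ds}\beta_2|\les\E(Z)$. For a large constant $C_0$, the functional $\beta=C_0\beta_1+\beta_2$ therefore satisfies
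\begin{gather}
-\frac d{ds}\beta(G,u_s)\ge\E(Z(G,u_s))-C_2\E^*(G),\label{flow}\\
0\le\beta(G,u)\le\e N^*(G)+C_\e N(u).\label{size}
\end{gather}

We also need to know what is gained by updating $G$. If $|G'|=\gamma(|G|,|g|)$, then
\begin{equation}\label{gain}
\beta(G',u)-\beta(G,u)\gtrsim N^*(G')-N^*(G).
\end{equation}
Indeed, the choice of $m$ gives $m(\gamma(r,1))-m(r)\gtrsim\gamma(r,1)^{q'}-r^{q'}$ for all $r\ge0$. Where $u=0$ we have $|G'|=|G|$. Elsewhere $|u||g|^{1-q'}=R^{(p-1)(p'-q')}\approx|G'|_{q'}^{p'-q'}$. The increase of $|g|$ caused by the update can only increase $\beta_2$, because $m_1\ge0$. So the left side of \eqref{gain} is at least a constant times
$$\int_X|G'|_{q'}^{p'-q'}\big(|G'|_{q'}^{q'}-|G|_{q'}^{q'}\big)d\mu\ge\int_X\big(|G'|_{q'}^{p'}-|G|_{q'}^{p'}\big)d\mu.$$

Start with $G_0=0$ and $I_0=0$. Given $G_{k-1}$, put
$$I_k=\int_{t_k}^{2t_k}\E(Z(G_{k-1},u_s))\,ds,$$
and choose $s_k\in[t_k,2t_k]$ at which the integrand is at most $I_k/t_k$. Let $R_k$ and $g_k$ be associated with $(G_{k-1},u_{s_k})$. Lemma~\ref{glue} in the dual space provides $G_k$ with
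$$|G_k|=\gamma(|G_{k-1}|,|g_k|),\qquad t_k\E^*(G_k)\le C_1I_k.$$
Take $\Lambda\ge4C_1C_2$. We telescope twice. First, integrating \eqref{flow} over $[2t_{k+1},2t_k]$ gives
$$\beta(G_k,u_{2t_{k+1}})\ge\beta(G_{k-1},u_{2t_{k+1}})\ge\beta(G_{k-1},u_{2t_k})+I_k-\tfrac12I_{k-1}.$$
Hence $\sum_{k\le n}I_k\le2\beta(G_n,u_{2t_{n+1}})$. Second, integrating \eqref{flow} over $[s_{k+1},s_k]$ gives $\beta(G_k,u_{s_{k+1}})\ge\beta(G_k,u_{s_k})-2C_1C_2I_k$. Together with \eqref{gain} and \eqref{size}, this yields
$$N^*(G_n)\les\beta(G_n,u_{s_n})+\sum_{k\le n}I_k\les\e N^*(G_n)+C_\e N(f).$$
Thus $N^*(G_n)\les N(f)$.

It remains to return to $u$. The functions $W_k=|G_k|_{q'}^{p'-1}\approx R_k$ are nondecreasing in $k$, and $R_k^{p-q}|u_{s_k}|^{q-1}\le|G_k|$. Fix $x$. If $W_k(x)=0$, then $u_{s_k}(x)=0$. Group the other indices according to the condition $2^{j-1}<W_k(x)\le2^j$. If $l$ is the last index of such a group, then
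$$\big|\max_{k\text{ in the group}}|u_{s_k}|\big|_q^{q-1}\les2^{-j(p-q)}|G_l|_{q'}\le2^{j(q-1)}.$$
Summing a geometric series gives $\big|\max_k|u_{s_k}|\big|_q\les W_n$. Since $\int W_n^p\,d\mu=p'N^*(G_n)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By density and monotone convergence, we may take $\Omega$ finite and restrict the supremum to finitely many $t$. Put $L_j=j(I-T_{1/j})+j^{-1}I$. The semigroups $e^{-tL_j}$ satisfy the assumptions of Section~\ref{s2}. They converge strongly to $T_t$, locally uniformly in $t$. So we may work under those assumptions.

Let $\varpi(\tau)=(4\pi\tau^3)^{-1/2}e^{-1/(4\tau)}$. Subordination and integration by parts give
$$P_s=\int_0^\infty\varpi(\tau)T_{s^2\tau}\,d\tau=-\int_0^\infty\tau\varpi'(\tau)A_{s^2\tau}\,d\tau,\qquad-\int_0^\infty\tau\varpi'(\tau)\,d\tau=1.$$
Also $|A_tf-A_{t'}f|\le(1+|\log_2(t'/t)|)\mathcal O(f)$. Therefore
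$$|A_tf-P_sf|\les(1+|\log(s^2/t)|)\,\mathcal O(f).$$
In the notation of Lemma~\ref{lac}, this gives $|A_tf|\les\max_k|u_{s_k}|+\mathcal O(f)$ for $t_n^2\le t\le t_1^2$. As $t_0$ and $n$ are arbitrary, Lemmas~\ref{osc} and \ref{lac} prove \eqref{max}.

For a single operator $T$, consider its \emph{suspension}, the semigroup on $L_p([0,1);L_p(X))$ given by
$$(T_tF)(\sigma)=T^{\lfloor\sigma+t\rfloor}F(\sigma+t-\lfloor\sigma+t\rfloor).$$
It is strongly continuous, and it is $\ell_q$-contractive or regular if $T$ is. For the constant function $F=f$ we have $A_nF(\sigma)=(1-\sigma)a_n(T)f+\sigma Ta_n(T)f$. Hence
$$a_n(T)f=\int_0^1(4-6\sigma)A_nF(\sigma)\,d\sigma.$$
Thus, for any lattice $E$, inequality \eqref{max} for the suspension implies its discrete analogue for $T$.
\end{proof}

\section{Proofs of Theorems~\ref{umd} and \ref{sharp}}\label{s4}

\begin{proof}[Proof of Theorem~\ref{umd}]
Using Riemann sums, it suffices to treat finitely many averages $a_k(T)$, $k\le m$, of one $\theta$-regular operator. Compressing $T$ by conditional expectations of finite rank and changing the density, we may assume $L_p(X)=\ell_p^n$. Define $p_0\in(1,\infty)$ by $1/p=(1-\theta)/p_0+\theta/2$, and put $p_1=2$. Let $\B_0$ be the space of matrices with the regular norm on $\ell_{p_0}^n$, and let $\B_1=\B(\ell_2^n)$.

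We first show that $\|T\|_{(\B_0,\B_1)_\theta}\le1$, by Pisier's duality argument \cite{Pi}. For $j=0,1$, consider the matrices $\phi_{xy}=g_x(f_y)$, where $f\in\ell_{p_j}^n(Y)$ and $g\in\ell_{p_j'}^n(Y^*)$ have norm less than one. Here $Y$ is any Banach space if $j=0$, and any Hilbert space if $j=1$. These matrices form a convex balanced set which norms $\B_j$. So the set contains the open unit ball of $\B_j^*$.

Given such a factorization, equip $\C^n$ with the norm $(\|\sum c_yf_y\|^2+\e|c|^2)^{1/2}$ for a small $\e>0$, and call this space $Y_\phi$. The canonical basis has norm less than one in $\ell^n_{p_j}(Y_\phi)$, and the rows of $\phi$ have norm less than one in $\ell^n_{p_j'}(Y_\phi^*)$. The same space serves for all matrices near $\phi$.

Now let $\phi(\zeta)$ be bounded and continuous on the closed strip and analytic inside, with $\sup_{j,t}\|\phi(j+it)\|_{\B_j^*}<1$. By compactness, we can choose the spaces $Y_{\phi(j+it)}$ measurably from a finite list. Their interpolation space $Y$ at $\theta$ is $\theta$-Euclidean. By the interpolation and duality theorems for families \cite{CC}, the canonical basis has norm at most one in $\ell_p^n(Y)$, and the rows of $\phi(\theta)$ have norm at most one in $\ell_{p'}^n(Y^*)$. Hence $|\sum T_{xy}\phi_{xy}(\theta)|\le1$, which proves our claim.

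After multiplying $T$ by a scalar arbitrarily close to one, we thus have $T=T(\theta)$ for a bounded analytic family with $\|T(j+it)\|_{\B_j}\le1$. Put $\lambda=\theta/\eta<1$ and $1/s=(1-\lambda)/p_0+\lambda/2$. On the line $\re\zeta=\lambda$, Stein interpolation shows that $T(\zeta)$ is $\ell_q$-contractive on $\ell_s^n$ for both $q=2/\lambda$ and $q=(2/\lambda)'$. Apply Theorem~\ref{main} for these two exponents and interpolate. We find that
$$f\mapsto\big(a_k(T(\zeta))f\big)_{k\le m}$$
is uniformly bounded from $\ell_s^n(L_2)$ to $\ell_s^n(L_2(\ell_\infty^m))$ on that line. On the line $\re\zeta=0$ it is uniformly bounded from $\ell_{p_0}^n(E_0)$ to $\ell_{p_0}^n(E_0(\ell_\infty^m))$, by \cite[Theorem~1]{Xu} applied to the suspension. Interpolating between the two lines at $\zeta=\theta=\eta\lambda$ gives the result.
\end{proof}

The negative part of Theorem~\ref{sharp} rests on the following construction.

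\begin{lem}\label{example}
Let $1<p<\infty$, $p\ne2$, and $K>0$. There are a contraction $T$ of $L_p[0,1]$, a simple function $f$ and an integer $n_0$ such that $T1=1$, the range of $T$ consists of simple functions, and
$$\big\|\max_{n\le n_0}|a_n(T)f|\big\|_2>K\|f\|_2.$$
\end{lem}

\begin{proof}
There are a real matrix $U$ on some $\ell_2^l$ with $0<\kappa=\|U\|<1$, a vector $h$ and an integer $n_0$ such that
\begin{equation}\label{U}
\big\|\max_{n\le n_0}|a_n(U)h|\big\|_2>2K\|h\|_2.
\end{equation}
This is the finite form of the example in \cite{Bu1}. Take a finite Menshov orthonormal system $(e_j)$ of simple functions whose maximal partial sum operator has large norm. Let $Ue_j=\lambda_je_j$ with $0<1-\lambda_1\ll1-\lambda_2\ll\cdots<1$, and $U=0$ on the orthogonal complement. Suitable averages $a_n(U)$ then approximate the partial sum projections.

Suppose $p<2$. Put
$$\varphi(z)=|1+z|^p-1-p\re z,\qquad Q(z)=\tfrac p2\big((p-1)(\re z)^2+(\operatorname{Im}z)^2\big).$$
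Then $\varphi$ is convex and $\varphi(z)\approx\min(|z|^2,|z|^p)$. The ratio $\varphi/Q$ is bounded, tends to $1$ at $0$, and tends to $0$ at infinity. For $c\in\C^l$ write $Q(c)=\sum Q(c_i)$.

Given $\delta>0$, every interval supports a real simple function $\zeta$ with
\begin{equation}\label{zeta}
\int\zeta=0,\quad\int\zeta^2=1,\quad\|\zeta\|_p<\delta,\quad\int\varphi(z\zeta)\le(1+\delta)Q(z)\quad(z\in\C).
\end{equation}
To see this, take $\zeta=n^{-1/2}\sum_{j=1}^n\Lambda^jr_j$, where the $r_j$ have mean zero and take the values $\pm1$ on disjoint sets of measure $\Lambda^{-2j}$. If $\Lambda$ is large, then for each $z$ the ratio $\varphi(z\zeta)/Q(z\zeta)$ exceeds $1+\delta/2$ on at most one of these sets. Each set contributes $1/n$ to $\int\zeta^2$. So it suffices to take $n$ large and then $\Lambda$ large.

Partition $[0,1]$ into intervals $X_1,\dots,X_{2n_0}$. By induction on $k$, we choose disjointly supported functions $\zeta_{k,1},\dots,\zeta_{k,l}$ of this kind in $X_k$. Once level $k$ has been chosen, put
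$$c_k(g)=\Big(\int g\zeta_{k,i}\Big)_{i\le l},\qquad m_k(c)=\inf\Big\{\int_{X_k}\varphi(g):c_k(g)=c\Big\}.$$
The function $m_k$ is convex and vanishes at $0$. Apply Young's inequality for $\varphi$ and its Legendre conjugate to $g$ and the bounded function $\sum_i\nabla Q(c_i)\zeta_{k,i}$. It gives $m_k(c)\ge(1-o(1))Q(c)$ as $c\to0$. For large $c$, $m_k(c)$ is at least a positive multiple of $|c|^p$. Hence for some $\delta_k>0$
$$m_k(c)\ge\min\big(\kappa Q(c),\delta_k|c|^p\big),\qquad c\in\C^l.$$
By \eqref{zeta}, we can choose level $k+1$ so that for all $c$
$$\int\varphi\Big(\sum_ic_i\zeta_{k+1,i}\Big)\le\min\big(\kappa^{-1}Q(c),\delta_k|c|^p\big).$$
Define
$$Sg=\sum_{k<2n_0}\sum_i(Uc_k(g))_i\,\zeta_{k+1,i},\qquad Tg=\int g+Sg.$$
Since $U$ is real, $Q(Uc)\le\kappa^2Q(c)$. Therefore $\int\varphi(Sg)\le\sum_km_k(c_k(g))\le\int\varphi(g)$. When $\int g=0$, this says that $\|T(1+g)\|_p\le\|1+g\|_p$. By homogeneity and continuity, $T$ is a contraction.

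Let $f=\sum_{k,i}h_i\zeta_{k,i}$. For $k>n_0$ and $n\le n_0$ we have $a_n(T)f=\sum_i(a_n(U)h)_i\zeta_{k,i}$ on $X_k$. So \eqref{U} gives the assertion.

For $p>2$, take the adjoint of the operator built for $p'$ and the transpose of $U$. It fixes $1$ and maps level $k+1$ to level $k$ through $U$. The same computation applies on the levels $k\le n_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(i) For $p\le q\le2$, the space $\ell_q$ embeds isometrically into $L_p$, so every contraction of $L_p$ is $\ell_q$-contractive. By duality the same holds for $2\le q\le p$. Theorem~\ref{main} now gives the positive assertion.

Conversely, suppose that $\ell_q$ is $p$-admissible. By suspension, the discrete inequality holds for all contractions. Taking direct sums shows that its constant is uniform. Considering $a_2(T)$, we see that all bounded operators on $L_p$ extend to $L_p(\ell_q)$. By Kwapie\'n's theorem \cite{Kw}, $\ell_q$ is then isomorphic to a subspace of a quotient of an $L_p$-space. Type and cotype force $q$ to lie between $p$ and $2$.

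It remains to exclude $q=2$. For $p=2$ this is done by \eqref{U}. For $p\ne2$, take $T$ and $f$ from Lemma~\ref{example}. Apply the discrete $\ell_2$-valued inequality to the contraction $T^{\otimes m}$ of $L_p([0,1]^m)$ and the functions $m^{-1/2}f(x_j)$, $j\le m$. Put $F=\max_{n\le n_0}|a_n(T)f|$. As $T1=1$, we get
$$\Big\|\Big(\frac1m\sum_jF(x_j)^2\Big)^{1/2}\Big\|_p\les\Big\|\Big(\frac1m\sum_j|f(x_j)|^2\Big)^{1/2}\Big\|_p.$$
The law of large numbers gives $\|F\|_2\les\|f\|_2$, which is impossible for large $K$.

(ii) The condition is necessary by (i). Suppose that it holds, and let first $p<2$. Then $E$ has cotype $2$, so it satisfies a lower $2$-estimate. By Krivine's theorem \cite{Kr}, an infinite-dimensional lattice contains the spaces $\ell_\sigma^n$ uniformly on disjoint vectors, where $\sigma$ is the infimum of the exponents of its lower estimates. Hence $E$ is $r$-concave for some $r\in(p,2)$; see \cite[Section 1.f]{LT}.

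We now use an idea of Schechtman \cite{Sch}. Fix $q\in(r,2)$ and an isomorphic embedding $V:E\to L_p$. Let $\xi_i$ be independent, identically distributed, rotation invariant complex $q$-stable variables. For finitely many disjoint $e_i\in E$, Jensen's inequality and $r$-concavity give
$$\Big\|\sum c_ie_i\Big\|_E\approx\Big(\mathbb E\Big\|\sum\xi_ic_ie_i\Big\|_E^p\Big)^{1/p}\approx\Big\|\Big(\sum|c_i|^q|Ve_i|^q\Big)^{1/q}\Big\|_p.$$
So the finite-dimensional sublattices of $E$ are uniformly lattice isomorphic to sublattices of $L_p(\ell_q)$. The lattice $L_p(\ell_q)$ is $p$-admissible by (i) and Fubini's theorem. As $E$ is reflexive, simple functions are dense in it, and \eqref{max} follows.

For $p>2$, the lattice $E$ has type $2$. Krivine's theorem for upper estimates shows that $E$ is $r$-convex for some $r\in(2,p)$. By the preceding argument, the finite-dimensional sublattices of $E^*$ embed uniformly as sublattices of $L_{p'}(\ell_{q'})$, for any fixed $q\in(2,r)$. Now \eqref{max} is equivalent to
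$$\Big\|\sum_kA_{t_k}^*g_k\Big\|_{L_{p'}(X;E^*)}\les\Big\|\sum_k|g_k|\Big\|_{L_{p'}(X;E^*)}$$
for all finite families $(t_k)$ and $(g_k)$. By (i), this holds with $L_{p'}(\ell_{q'})$ in place of $E^*$. It passes to sublattices, and hence to $E^*$.
\end{proof}

\section{Further remarks and problems}

Theorem~\ref{main} has the usual consequence for almost everywhere convergence. Let $P$ be the mean ergodic projection of the semigroup.

\begin{prop}
In the setting of Theorem~\ref{main}, let $f\in L_p(X;L_q(\Omega))$. Then $A_tf\to f$ as $t\to0$ and $A_tf\to Pf$ as $t\to\infty$, almost everywhere on $X\times\Omega$.
\end{prop}

\begin{proof}
By \eqref{max} and linearity, it suffices to treat scalar $f$ in a dense subspace of $L_p(X)$. Let $-L$ be the generator. If $f$ is in its domain, then $|A_tf-f|\le\int_0^t|T_sLf|\,ds\to0$ almost everywhere. For the second limit we may take $f=Lg$, so that $A_tf=(g-T_tg)/t$. The functions
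$$g_n=\sup_{n\le t\le n+1}|T_tg|\le|T_ng|+\int_n^{n+1}|T_sf|\,ds$$
are bounded in $L_p$. Hence $\sum(g_n/n)^p<\infty$ almost everywhere.
\end{proof}

There is also a counterpart of the sectorial inequality \cite[Theorem~2]{Xu}, with no loss in the angle. Write $\Sigma_\sigma=\{z\ne0:|\arg z|<\sigma\}$.

\begin{prop}
In the setting of Theorem~\ref{main}, suppose that the semigroup has an analytic, $\ell_q$-contractive extension to $\Sigma_{\sigma_0}$, where $0<\sigma_0\le\pi/2$. Then for every $\sigma<\sigma_0$
$$\big\|\sup_{z\in\Sigma_\sigma}|T_zf|\big\|_{L_p(X;L_q)}\le C_{p,q,\sigma,\sigma_0}\|f\|_{L_p(X;L_q)}.$$
\end{prop}

\begin{proof}
Let $\sigma<\sigma_1<\sigma_0$ and $S(\zeta)=\int_0^\zeta T_wf\,dw$. For $z\in\Sigma_\sigma$, Cauchy's formula gives
$$T_zf=\frac1{2\pi i}\int_{\partial\Sigma_{\sigma_1}}\Big(\frac1{(\zeta-z)^2}-\frac1{(\zeta+z)^2}\Big)S(\zeta)\,d\zeta.$$
So $|T_zf|\le C\sup_{\zeta\in\partial\Sigma_{\sigma_1}}|S(\zeta)/\zeta|$. Apply Theorem~\ref{main} to the two semigroups $\{T_{te^{\pm i\sigma_1}}\}_{t>0}$.
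\end{proof}

Theorem~\ref{sharp} is complete for the lattices $\ell_q$, but not for general lattices. Its proof shows that a $p$-admissible lattice is isomorphic to a subspace of a quotient of an $L_p$-space and does not contain the spaces $\ell_2^n$ uniformly on disjoint vectors.

\begin{problem}
For $p\ne2$, do these two conditions characterize $p$-admissible lattices?
\end{problem}

We also do not know whether Theorem~\ref{umd} holds under a hypothesis as weak as that of Theorem~\ref{main}. The argument of Section~\ref{s3} uses the explicit form of the duality map of $L_p(L_q)$.

\begin{problem}
Let $E$ be a UMD lattice and $1<q<\infty$, $q\ne2$. Does \eqref{max} hold for every semigroup which is contractive on $L_p(X;E(\ell_q))$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{Ak} M.~A. Akcoglu, A pointwise ergodic theorem in $L_p$-spaces, \emph{Canad. J. Math.} 27 (1975).
\bibitem{An} T. Ando, Contractive projections in $L_p$ spaces, \emph{Pacific J. Math.} 17 (1966).
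\bibitem{Bu1} D.~L. Burkholder, Semi-Gaussian subspaces, \emph{Trans. Amer. Math. Soc.} 104 (1962).
\bibitem{Bu2} D.~L. Burkholder, Explorations in martingale theory and its applications, Lecture Notes in Math. 1464, Springer, 1991.
\bibitem{CD1} A. Carbonaro and O. Dragi\v cevi\'c, Functional calculus for generators of symmetric contraction semigroups, \emph{Duke Math. J.} 166 (2017).
\bibitem{CD2} A. Carbonaro and O. Dragi\v cevi\'c, On semigroup maximal operators associated with divergence-form operators with complex coefficients, arXiv:2207.11045.
\bibitem{ChD} S. Charpentier and L. Deleaval, On a vector-valued Hopf--Dunford--Schwartz lemma, \emph{Positivity} 17 (2013).
\bibitem{CC} R. Coifman, M. Cwikel, R. Rochberg, Y. Sagher and G. Weiss, A theory of complex interpolation for families of Banach spaces, \emph{Adv. Math.} 43 (1982).
\bibitem{DE} L. Diening and F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, \emph{Forum Math.} 20 (2008).
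\bibitem{GHR} H. Ghorui, G. Hong and S.~K. Ray, Akcoglu's maximal ergodic theorem on non-commutative $L_p$-spaces, arXiv:2612.15450.
\bibitem{Kr} J.-L. Krivine, Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es, \emph{Ann. of Math.} 104 (1976).
\bibitem{Kw} S. Kwapie\'n, On operators factorizable through $L_p$ space, \emph{M\'em. Soc. Math. France} 31--32 (1972).
\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.
\bibitem{Pi} G. Pisier, Complex interpolation between Hilbert, Banach and operator spaces, \emph{Mem. Amer. Math. Soc.} 208 (2010).
\bibitem{RdF} J.~L. Rubio de Francia, Martingale and integral transforms of Banach space valued functions, Lecture Notes in Math. 1221, Springer, 1986.
\bibitem{Ru} W. Rudin, $L^p$-isometries and equimeasurability, \emph{Indiana Univ. Math. J.} 25 (1976).
\bibitem{Sch} G. Schechtman, Matrix subspaces of $L_1$, \emph{Studia Math.} 215 (2013).
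\bibitem{Xu} Q. Xu, $H^\infty$ functional calculus and maximal inequalities for semigroups of contractions on vector-valued $L_p$-spaces, \emph{Int. Math. Res. Not.} (2015); arXiv:1402.2344.
\end{thebibliography}

\end{document}
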